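\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\red}{\mathrm{red}}

\begin{document}

\title[Vector fields and the Bogomolov--Miyaoka--Yau inequality.]{Vector fields on canonically polarized surfaces and the Bogomolov--Miyaoka--Yau inequality.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a canonically polarized surface in characteristic $p$, with Euler number $e(X)$. We prove that if $p>10^6$ and $K_X^2\le 3e(X)$, then $\Aut(X)$ is reduced. The bound on $p$ does not depend on $K_X^2$. More precisely, the supremum of $e(X)/K_X^2$ over the surfaces with non reduced automorphism scheme has order exactly $(\log p)/p$. It follows that the connected components of the moduli stack of smooth canonically polarized surfaces which meet characteristic zero all become Deligne--Mumford after one fixed integer is inverted.
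\end{abstract}

\maketitle

\section{Introduction}

A canonically polarized surface is a projective surface $X$ over an algebraically closed field, with at worst rational double points and with $K_X$ ample. Its automorphism scheme is finite. In characteristic $p>0$ it can be non reduced~\cite{La83},~\cite{ST26}, which happens exactly when $\alpha_p$ or $\mu_p$ acts nontrivially on $X$. Such surfaces are the points at which the moduli stack fails to be Deligne--Mumford.

The aim of this paper is to locate them in the geography of surfaces. Tziolas~\cite{Tz17} asked for numerical conditions, preferably deformation invariant, under which $\Aut(X)$ is reduced, and showed that it is reduced when $p$ exceeds a non explicit bound depending on the Hilbert polynomial. In~\cite{Tz20a} he proved that a surface with a vector field is unirational and simply connected if $p$ exceeds an explicit function of $K_X^2$, and in~\cite{Tz20b} he excluded $\mu_p$-actions when $\log p>9!\,e^{7K_X^2}$. For a given $p$, these results concern only a bounded family of surfaces. Our first theorem applies to all volumes at once. We write $e(X)$ for the $\ell$-adic Euler number, which is $c_2(X)$ if $X$ is smooth.

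\begin{theorem}\label{thmA}
Let $X$ be a canonically polarized surface in characteristic $p>10^6$. If $K_X^2\le 3e(X)$, then $\Aut(X)$ is reduced.
\end{theorem}

The hypothesis is the Bogomolov--Miyaoka--Yau inequality, which every canonically polarized surface in characteristic zero satisfies~\cite{Mi84}. Since $K^2$ and $c_2$ are locally constant in smooth families, we obtain the following.

\begin{corollary}\label{cor}
In the moduli stack over $\mathbb{Z}$ of smooth canonically polarized surfaces, every connected component with a point of characteristic zero is Deligne--Mumford over $\mathbb{Z}[1/N]$, where $N=(10^6)!$.
\end{corollary}

It was known that a smooth canonically polarized surface which lifts to $W_2(k)$ has no vector fields~\cite[Section 4]{Tz17}. This is also stated there for lifts to characteristic zero, but the proof uses the Deligne--Illusie vanishing theorem, which needs a lift to $W_2(k)$. Corollary~\ref{cor} covers lifts over arbitrarily ramified rings, and Theorem~\ref{thmA} needs no lift at all.

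In fact a vector field makes the inequality fail by a large factor, whose order we determine.

\begin{theorem}\label{thmB}
There is an absolute constant $c$ such that the following holds for every canonically polarized surface $X$ in characteristic $p>0$.
\begin{enumerate}
\item If $\alpha_p$ acts nontrivially on $X$, then $e(X)\le 20000\,K_X^2/p$.
\item If $\mu_p$ acts nontrivially on $X$, then $e(X)\le c\,K_X^2(\log p)/p$.
\item If $\mu_p$ acts nontrivially and $X$ is smooth, then $c_2(X)\le c\,K_X^2(\log p)/p^2$.
\end{enumerate}
The bounds $(1)$ and $(2)$ are attained up to an absolute factor for every large $p$. For every $p\equiv1 \bmod 4$ there is a surface as in $(3)$ with $K_X^2=2p^2c_2(X)$.
\end{theorem}

The numerical constants have not been optimized, and $c$ has not been computed. We do not know whether the logarithm is needed in (3), or whether (1) improves for smooth surfaces.

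The ideas of the proofs are as follows. Like~\cite{Tz20b}, we let the vector field $D$ act on pluricanonical forms. Its eigenspaces turn out to have dimension $O(K_X^2/p)$. If $D^p=0$, a statement of Brian\c{c}on--Skoda type shows that $D^3$ kills the restriction of these forms to the zero scheme of $D$. This bounds $e(X)$ by the number of Jordan blocks. If $D^p=D$, there are many eigenvalues, so a typical eigenvector vanishes to high order at every fixed point, and there are few fixed points. For the sharp bounds we pass to the quotient, following Rudakov and Shafarevich~\cite{RS76}. This divides the volume by $p$ and preserves the Euler number. When $X$ is smooth, it can be done twice.

The paper is organized as follows. Section~\ref{sec-prelim} recalls known results and bounds the eigenspaces. Section~\ref{sec-euler} relates $e(X)$ to the zeros of $D$. Section~\ref{sec-main} proves Theorem~\ref{thmA} and the inequalities of Theorem~\ref{thmB}, using three auxiliary results which are proved in Sections~\ref{sec-lemmas} and~\ref{sec-klt}. Section~\ref{sec-ex} constructs the examples.

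\section{Notation-Terminology}

The ground field $k$ is algebraically closed of characteristic $p$. Noether's inequality $K_X^2\ge 2p_g-4$ holds in all characteristics~\cite{Li08}. So the minimal resolution $\tilde X$ of a canonically polarized surface $X$ satisfies
\begin{equation}\label{noether}
e(X)\le c_2(\tilde X)\le 5K_X^2+36\le 41K_X^2 .
\end{equation}
This gives the inequalities of Theorem~\ref{thmB} for $p\le 465$. From now on $p>5$. We write $K$ for $K_X$, and $A\ll B$ if $A\le cB$ for an absolute constant $c$.

Nontrivial actions of $\alpha_p$ and $\mu_p$ correspond to nonzero vector fields $D$ with $D^p=0$ and $D^p=D$ respectively. The letter $D$ always denotes such a vector field. It acts on pluricanonical forms by the Lie derivative. This action is nilpotent if $D^p=0$. If $D^p=D$, it is diagonalizable with eigenvalues in $\mathbb{F}_p$, called weights.

The fixed locus $\mathrm{Fix}(X)$ is defined by the ideal generated by $D(\OO_X)$, and $\Delta=\dv D$ is its divisorial part. If $D^p=D$, then at a smooth fixed point there are coordinates in which $D=\lambda x\partial_x+\mu y\partial_y$, with $\lambda,\mu\in\mathbb{F}_p$ and $\lambda\neq0$. In particular the fixed scheme is smooth there.

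Let $\pi\colon X\to Y$ be the quotient of a normal surface by $D$. It is a universal homeomorphism of degree $p$, and by~\cite{RS76}
\begin{equation}\label{RS}
K_X\sim\pi^*K_Y+(p-1)\dv D.
\end{equation}
This also holds on birational models, where $D$ may have poles. A curve $C$ is \emph{integral for $D$} if it is tangent to the saturated foliation generated by $D$. In this case $\pi^*\pi(C)=C$, and otherwise $\pi^*\pi(C)=pC$.

The double dual of $\Omega^1_X$ is denoted by $\Omega^{[1]}_X$. For singularities of pairs we follow~\cite{Ko13}.

\section{Preliminary Results.}\label{sec-prelim}

\subsection{Results from the literature.}

\begin{theorem}[{\cite[Theorem II.1.7]{Ek88}, \cite[Theorem 1.2]{CFHR99}}]\label{ekedahl}
Let $X$ be a canonically polarized surface in characteristic $p>2$. Then $H^1(X,mK)=0$ for $m\ne0,1$. Moreover $5K$ is very ample, and so is $4K$ if $K^2\ge2$.
\end{theorem}

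\begin{theorem}[{\cite[Theorem 4.0.4]{Po24}}]\label{posva}
A $p$-closed foliation of rank one on a normal surface is generated, on a suitable resolution and in suitable formal coordinates at each point, by $\partial_x$ or by $x\partial_x+\lambda y\partial_y$ with $\lambda\in\mathbb{F}_p^*$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.2]{Da20}}]\label{das}
There is an integer $m>0$, independent of $k$, such that $|\lfloor m(K_Y+\Theta)\rfloor|$ is birational for every projective log canonical surface pair $(Y,\Theta)$ with $K_Y+\Theta$ big and with coefficients of the form $1-1/j$.
\end{theorem}

\subsection{Eigenspaces of a vector field.}

In this subsection $X$ is canonically polarized and carries a vector field $D$.

\begin{proposition}\label{eigen}
Let $V\subset H^0(X,mK)$, $m\ge1$, be an eigenspace of $D$ of dimension $d\ge2$. Then
\[
p-3\le m(m+1)K^2\qquad\text{and}\qquad d\le 2+\frac{m(m+1)K^2}{p-3}.
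\]
\end{proposition}

\begin{proof}
Let $T\subset\mathbb{P}^{d-1}$ be the image of the map defined by $V$. Then $D$ kills $k(T)$. If $T$ is a surface, then $d\ge3$, $\deg T\ge d-2$, and the map has degree at least $p$. So $p(d-2)\le m^2K^2$, which suffices.

Suppose that $T$ is a curve. Let $B$ be the smooth curve whose function field is the algebraic closure of $k(T)$ in $k(X)$. If $B\to T$ is inseparable, a general member of $|V|$ contains at least $p(d-1)$ fibers of $X\dashrightarrow B$, counted with multiplicity. Then $p(d-1)\le mK^2$, which again suffices. Otherwise $D$ kills $k(B)$. A general fiber $F\subset X$ is reduced and irreducible~\cite[Corollary 7.3]{Ba01}, and $D$ restricts to a nonzero vector field on it.

\textbf{Claim:} $p_a(F)\ge(p-1)/2$.

Suppose that $D$ has a pole of order $n\ge1$ at a point of the normalization of $F$. Let $S$ be the set of orders at this point of the functions in the local ring of $F$. If $s\in S$ and $0<s<p$, then $s-n-1\in S$, so by induction $n+1$ divides $s$. Hence $S$ has at least $(p-1)/2$ gaps, and the claim follows. If $D$ has no pole, then $F$ has geometric genus at most $1$. As $X$ is of general type, the general fiber of a resolution of $X\dashrightarrow B$ is then singular. Its arithmetic genus is at most $p_a(F)$, and is at least $(p-1)/2$ by Tate's theorem on genus change~\cite{Ta52}. This proves the claim.

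A general $\Gamma\in|V|$ contains $d-1$ distinct such fibers, and $h^0(\OO_\Gamma)=1$ by Theorem~\ref{ekedahl}. Therefore
\[
(d-1)(p-1)/2\le h^1(\OO_\Gamma)=1+m(m+1)K^2/2,
\]
and so $(d-1)(p-3)\le m(m+1)K^2$.
\end{proof}

\begin{proposition}\label{linear}
If $hK$ is very ample, then $p-3\le(4h+1)(4h+2)K^2$. Consequently, if $p>465$, then $4K$ is very ample and $p-3\le306K^2$.
\end{proposition}

\begin{proof}
Put $H=hK$. By Proposition~\ref{eigen}, it suffices to find an eigenspace of dimension at least $2$ in $H^0(2H)$ or in $H^0(4H+K)$. Suppose that there is none.

\textit{Case 1: $D^p=0$.} Then $H^0(2H)$ is a single Jordan block. So is $H^0(H)$, because independent invariant sections $s,s'$ give independent invariant sections $s^2,ss'$. Choose a basis $s_0,\dots,s_r$ of $H^0(H)$ with $Ds_0=0$ and $Ds_i=s_{i-1}$. Here $r<p$. The kernel of $D^{i+1}$ on $H^0(2H)$ is spanned by $s_0s_0,\dots,s_0s_i$, and $D^i(s_1s_{i-1})=is_0^2$. So $s_1s_{i-1}-is_0s_i$ is a linear combination of the $s_0s_j$ with $j<i$. By induction every $s_i/s_0$ is a polynomial in $s_1/s_0$, which contradicts very ampleness.

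\textit{Case 2: $D^p=D$.} Let $(s_a)$ be an eigenbasis of $H^0(H)$. The Jacobians
\[
J_{abc}=s_a^3\,d(s_b/s_a)\wedge d(s_c/s_a)\in H^0(3H+K)
\]
are alternating in $a,b,c$. Put $\eta_{abc}=J_{abc}/(s_as_bs_c)$. The sections $s_{c'}J_{abc}$ and $s_cJ_{abc'}$ have the same weight, so $\eta_{abc}$ and $\eta_{abc'}$ are linearly dependent over $k$. Now $J_{abc}\neq0$ if and only if the $1$-jets of $s_a,s_b,s_c$ form a basis at the generic point, and any two such bases are connected by exchanging one element at a time. So all $\eta_{abc}$ are constant multiples of one rational $2$-form $\eta$. At every smooth point some $J_{abc}$ does not vanish. Hence $\eta^{-1}$ is a nonzero section of $-K$, which is absurd.

For the last statement, $h=5$ gives $p-3\le462K^2$. Thus $K^2\ge2$, and we can take $h=4$.
\end{proof}

\section{The Euler number of a surface and the zeros of a vector field.}\label{sec-euler}

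In this section $X$ is any projective surface with rational double points and a vector field $D$. Let $b(X)$ be the number of its singular points of type $A_n$ with $p\mid n+1$. Each of them contributes at least $p-1$ to $c_2(\tilde X)-e(X)$. So if $X$ is canonically polarized and $e(X)>0$, then (\ref{noether}) gives
\begin{equation}\label{bad}
b(X)\le 41K^2/(p-1).
\end{equation}
Let $I\subset\OO_X(-\Delta)$ be the image of the contraction $\iota_D\colon\Omega_X^{[1]}\to\OO_X$. Let $Z$ be the subscheme defined by $I$, and let $z$ be the length of $\OO_X(-\Delta)/I$.

\begin{proposition}\label{index}
We have $e(X)-b(X)=z+2\chi(\OO_\Delta)$. If $M$ is a nef line bundle, then $e(X)-b(X)\le2\chi(M|_Z)$.
\end{proposition}

\begin{proof}
Apply Riemann--Roch for local complete intersections~\cite[Corollary 18.3.1]{Fu98} to $\OO_X$. It shows that the virtual second Chern number of $X$ is $c_2(\tilde X)$. The perfect complex $\mathcal{E}=R\mathcal{H}om(\Omega^1_X,\omega_X)$ has rank $2$ and the same Chern classes as $\Omega_X^1$. Hence
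\[
\chi(M)-\chi(\mathcal{E}\otimes M)+\chi(K+M)=c_2(\tilde X).
\]
The cohomology sheaves of $\mathcal{E}$ are $\Omega_X^{[1]}$ in degree $0$ and, in degree $1$, a sheaf whose length is the total Tjurina number. For $p>5$ the rational double points have their classical equations~\cite{Ar77}, so this length is $c_2(\tilde X)-e(X)+b(X)$. Thus
\[
\chi(M)-\chi(\Omega_X^{[1]}\otimes M)+\chi(K+M)=e(X)-b(X).
\]
The kernel of $\iota_D$ is $\OO_X(K+\Delta)$. By Serre duality,
\[
\chi(K+\Delta+M)-\chi(K+M)=-\chi(M^{-1}|_\Delta)=M\cdot\Delta-\chi(\OO_\Delta).
\]
Therefore $\chi(M|_Z)=e(X)-b(X)+M\cdot\Delta-\chi(\OO_\Delta)$. On the other hand, $\chi(M|_Z)=z+M\cdot\Delta+\chi(\OO_\Delta)$. The two statements follow by subtracting and adding these equations.
\end{proof}

\begin{corollary}\label{fix}
If $D^p=D$, then $e(X)\le e(\mathrm{Fix}(X))+b(X)$.
\end{corollary}

\begin{proof}
Let $X'\to X$ be the minimal resolution of the singular points fixed by $D$. Then $D$ lifts to $X'$. For points of type $D_n$ or $E_n$, every derivation lifts when $p>5$~\cite{Wa75}. For a fixed point of type $A_n$, $D$ lifts to the blow up. The only possible singular point there is the node of the exceptional conic. The conic is stabilized by $D$, so the node is fixed, and we conclude by induction.

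The surface $X'$ and the scheme $\mathrm{Fix}(X')$ are smooth along $\mathrm{Fix}(X')$. So Proposition~\ref{index} gives $e(X')-e(\mathrm{Fix}(X'))=b(X')\le b(X)$. Every exceptional curve is stabilized by $D$, since its self-intersection is negative. It is either fixed or has exactly two fixed points, and the points where two such curves meet are fixed. Hence $e(X')-e(\mathrm{Fix}(X'))=e(X)-e(\mathrm{Fix}(X))$.
\end{proof}

\section{$\alpha_p$ and $\mu_p$ actions on canonically polarized surfaces.}\label{sec-main}

Let $X$ be canonically polarized with a vector field $D$. We first state three auxiliary results and then deduce the theorems from them. The lemmas are proved in Section~\ref{sec-lemmas} and the proposition in Section~\ref{sec-klt}.

\begin{lemma}\label{BS}
Suppose that $D^p=0$. Let $\eta$ be a local generator of $\omega_X$, and write $D\eta=\theta\eta$. Then $\theta^3\in I$.
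\end{lemma}

\begin{lemma}\label{quot}
Suppose that $D^p=D$. Let $q=p$, or let $X$ be smooth and $q=p^2$. Then there are a klt pair $(Y,\Theta)$ and a finite purely inseparable morphism $\pi\colon X\to Y$ of degree $q$ such that:
\begin{enumerate}
\item $\pi^*(K_Y+\Theta)$ is a canonical divisor of $X$.
\item $\Theta=\sum(1-1/q_i)\Theta_i$, where $q_i\mid q$ and $\pi^*\Theta_i$ has multiplicity $q_i$.
\item If $q=p^2$, the curves $\Theta_i$ are pairwise disjoint.
\end{enumerate}
\end{lemma}

\begin{proposition}\label{klt}
In the situation of Lemma~\ref{quot}, $e(Y)\ll(K_Y+\Theta)^2\log q$.
\end{proposition}

\begin{proof}[Proof of the inequalities in Theorem~\ref{thmB}]
Parts (2) and (3) follow from Lemma~\ref{quot} and Proposition~\ref{klt}, because $e(Y)=e(X)$ and $(K_Y+\Theta)^2=K^2/q$.

For (1) we may assume that $p>465$ and $e(X)>0$. Put $M=\OO_X(27K)$. We first show that $H^1(I\otimes M)=0$. As $4K$ is very ample, $\Omega_X^{[1]}(8K)$ is globally generated on the smooth locus. Two general sections give an exact sequence
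\[
0\to\OO_X^{\oplus2}\to\Omega_X^{[1]}(8K)\to Q\to0.
\]
The sheaf $Q$ has no subsheaf of finite length, since the first two sheaves are reflexive. So it is a module over the degeneracy curve $R\in|17K|$, and it is globally generated outside a finite set. Now $H^1(\OO_R(19K))=0$, because $H^1(19K)=H^2(2K)=0$. It follows that $H^1(Q(19K))=0$, and hence $H^1(\Omega_X^{[1]}\otimes M)=0$. Since $H^2(28K+\Delta)=0$, we get $H^1(I\otimes M)=0$.

Thus $H^0(M)\to H^0(M|_Z)$ is surjective. The ideal $I$ contains $D(\OO_X)$, so $D$ acts on $M|_Z$, locally as multiplication by $27\theta$. By Lemma~\ref{BS}, $D^3$ kills $H^0(M|_Z)$. If $d$ is the dimension of the kernel of $D$ on $H^0(M)$, it follows that $h^0(M|_Z)\le3d$. Propositions~\ref{eigen} and~\ref{linear} give
\[
d\le2+\frac{756K^2}{p-3}\le\frac{1368K^2}{p-3}.
\]
By Proposition~\ref{index} and (\ref{bad}), $e(X)\le6d+b(X)\le8400K^2/p$.
\end{proof}

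\begin{proof}[Proof of Theorem~\ref{thmA}]
Suppose that $p>10^6$, that $K^2\le3e(X)$, and that $D$ exists. By Theorem~\ref{thmB}(1), $D^p=D$.

We claim that at least $r=2775=74\cdot75/2$ weights occur in $H^0(2K)$. As $e(X)>0$, we have $\chi(\OO_X)>0$, and so $h^0(2K)\ge K^2\ge(p-3)/306>r$. This proves the claim if all eigenspaces are lines. Otherwise Proposition~\ref{eigen} bounds their dimensions by $18K^2/(p-3)$, and there are at least $(p-3)/18>r$ weights.

Choose eigenvectors $s_1,\dots,s_r$ of distinct weights, with divisors $\Gamma_i\in|2K|$. At a general point of a component of $\Delta$ we have $D=\lambda x\partial_x$, so the order of vanishing of an eigenvector along this component determines its weight. Thus $\sum\Gamma_i\ge\binom r2\Delta$, and $K\cdot\Delta\le4K^2/(r-1)$. The Euler number of a projective curve is at most twice its number of components. Hence
\begin{equation}\label{curves}
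e(\Delta)\le2K\cdot\Delta\le8K^2/2774.
\end{equation}

The sections $sDs'-s'Ds$ with $s,s'\in H^0(4K)$ cut out the fixed scheme. So there is a divisor $\Delta+\Lambda\in|8K|$ such that $\Lambda$ contains all isolated fixed points and has no component in common with any $\Gamma_i$. Let $x$ be an isolated fixed point, with maximal ideal $\mathfrak{m}$. Those $s_i$ which are nonzero modulo $\mathfrak{m}^t$ are linearly independent modulo $\mathfrak{m}^t$. If $x$ is smooth, it follows that $(\Gamma_i\cdot\Lambda)_x<t$ for at most $t(t+1)/2$ indices $i$. If $x$ is a double point, then $(\Gamma_i\cdot\Lambda)_x$ is at least twice the $\mathfrak{m}$-adic order of $s_i$, and $\dim\OO_{X,x}/\mathfrak{m}^j=j^2$. The number of such indices is then at most $\lceil t/2\rceil^2\le t(t+1)/2$. In both cases
\[
\sum_{i=1}^r(\Gamma_i\cdot\Lambda)_x\ge\sum_{t=1}^{74}\Bigl(r-\frac{t(t+1)}2\Bigr)=\frac{146}{3}\,r.
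\]
Since $\Gamma_i\cdot\Lambda\le16K^2$, there are at most $24K^2/73$ isolated fixed points. Now Corollary~\ref{fix}, (\ref{curves}) and (\ref{bad}) give the contradiction
\[
e(X)\le\Bigl(\frac{24}{73}+\frac8{2774}+\frac{41}{10^6}\Bigr)K^2<\frac{K^2}3.\qedhere
\]
\end{proof}

\section{Proofs of Lemma~\ref{BS} and Lemma~\ref{quot}}\label{sec-lemmas}

\subsection{Proof of Lemma~\ref{BS}}

The argument is modeled on the proof of the Brian\c{c}on--Skoda theorem by Lipman and Teissier~\cite{LT81}. A related statement on separatrices of complex foliations is proved in~\cite{FGS22}.

\textbf{Claim:} There is a resolution $\sigma\colon X'\to X$ such that the union $B$ of the exceptional curves and the birational transform of $\Delta$ has simple normal crossings, and $D$ is locally a rational multiple of a nowhere vanishing section of $T_{X'}(-\log B)$.

Start with a resolution as in Theorem~\ref{posva}. Its two local forms are preserved by blow ups. So we may assume that $B$ has simple normal crossings and contains all singular points of the foliation. Let $\xi$ be a local generator of the foliation. For a non integral component $E=\{x=0\}$ of $B$, call the zeros of $\xi(x)|_E$ tangencies, and count them with multiplicity.

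Blow up a tangency, and use the chart $x=x'y$. If $\xi$ is singular at the point, the new generator is $\xi$ or $\xi/y$, and the number of tangencies on $E$ drops. If it is not, the new generator is $y\xi$. The number is then unchanged, but the tangency is now at a singular point. These blow ups create no tangencies, and each new exceptional curve is integral or everywhere transverse to the foliation. So we can remove all tangencies. Finally, blow up the points where two non integral components meet, which inserts an integral curve between them.

Now let $P$ be a point. If all branches of $B$ at $P$ are integral, then $\xi$ is logarithmic, and it does not vanish at $P$ as a logarithmic field. Indeed, if $P$ is singular for $\xi$ and $\{x=0\}$ is a branch, then the value of $\xi(x)/x$ at $P$ is an eigenvalue of $\xi$, so it is nonzero. If one branch $\{x=0\}$ is not integral, then $\xi(x)$ is a unit, and $x\xi$ is a nonvanishing logarithmic field. This proves the claim.

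By the claim, $\iota_D$ maps $\Omega^1_{X'}(\log B)$ onto $\OO_{X'}(-A)$ for a divisor $A$ supported on $B$. Only exceptional curves can have negative coefficient in $A$. Twisting gives an exact sequence
\begin{equation}\label{koszul}
0\to\omega_{X'}\to\Omega^1_{X'}(\log B)(-A-B)\xrightarrow{\ \iota_D\ }\OO_{X'}(-2A-B)\to0.
\end{equation}
Let $U$ be a small affine neighborhood of a point of $Z$, and put $U'=\sigma^{-1}(U)$. As $0=D^p\eta\equiv\theta^p\eta$ modulo $I$, the function $\theta$ vanishes at all points of $Z\cap U$. Hence $\dv\theta\ge B$ on $U'$.

We also have $\dv\theta\ge A$. To see this, take local coordinates on $U'$ adapted to $B$, and let $\delta_1,\delta_2$ be the standard commuting basis of $T_{X'}(-\log B)$. Write $D=f_1\delta_1+f_2\delta_2$ with $f_i\in\OO_{X'}(-A)$. Write $\eta=g\eta_0$, where $\eta_0$ is dual to $\delta_1\wedge\delta_2$. The divisor of $g$ is supported on $B$, so each $\delta_i(g)/g$ is regular. The $\delta_i$ preserve $\OO_{X'}(-A)$, and therefore
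\[
\theta=\sum_i\bigl(\delta_i(f_i)+f_i\,\delta_i(g)/g\bigr)\in\OO_{X'}(-A).
\]

Thus $\theta^3\in H^0(U',\OO_{X'}(-2A-B))$. Since $H^1(U',\omega_{X'})=0$ by~\cite[Theorem 10.4]{Ko13}, we have $\theta^3=\iota_D\alpha$ for a section $\alpha$ of the middle term of (\ref{koszul}). The form $\alpha$ is regular away from the exceptional curves, so it lies in $H^0(U,\Omega_X^{[1]})$. \qed

\subsection{Proof of Lemma~\ref{quot}}

We begin with a remark. Let $\rho\colon S\to S'$ be the quotient of a normal surface by a vector field $\delta=\delta^p\neq0$. Suppose that $(S,\Theta)$ is klt and that $\rho^*\Theta'=\Theta+(p-1)\dv\delta$. Then $(S',\Theta')$ is klt.

Indeed, let $E$ be a divisor over $S$ with valuation $\nu$, and let $E'$ be the corresponding divisor over $S'$. Let $a(E)$ and $a(E')$ be their log discrepancies. Put $o(E)=\min_f\nu(\delta f/f)$, the minimum being over nonzero rational functions. This is the order of $\delta$ along $E$ if $E$ is integral, and one less otherwise. Formula (\ref{RS}), on a model containing $E$, gives
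\[
\epsilon\,a(E')=a(E)-(p-1)\,o(E),\qquad \epsilon\in\{1,p\}.
\]
There is an $f\ne0$ with $\delta f=f$. So $o(E)\le0$, and $a(E')>0$.

Let $\pi_1\colon X\to Y_1$ be the quotient by $D$, and let $\Delta_1=\pi_1(\Delta)$, so that $\pi_1^*\Delta_1=p\Delta$. By the remark and (\ref{RS}), the pair $(Y_1,(1-1/p)\Delta_1)$ settles the case $q=p$.

Suppose now that $X$ is smooth. We construct a second $\mu_p$-action, on $Y_1$. The use of a vanishing theorem to continue an inseparable quotient goes back to Szpiro~\cite{Sz79} and Ekedahl~\cite{Ek87}.

Choose $f\in k(X)^*$ with $Df=f$, and let $\omega=\dlog(f^p)$, a rational $1$-form on $Y_1$. It does not depend on $f$, which is unique up to $k(Y_1)^*$. Locally on $Y_1$ there are vector fields $\partial$ with $\omega(\partial)=1$:
\begin{itemize}
\item Near a point which is not fixed, we can take $f$ to be a unit. Then $X$ is obtained from $Y_1$ by extracting the $p$-th root of $f^p$. As $X$ is smooth, $Y_1$ is smooth and $\omega$ is regular and nonvanishing.
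\item Near a fixed point, write $D=\lambda x\partial_x+\mu y\partial_y$ and lift $\lambda,\mu$ to integers. Then $Y_1$ is \'etale over the spectrum of $k[x^iy^j: p\mid\lambda i+\mu j]$, and we take $\partial(x^iy^j)=\frac{\lambda i+\mu j}{p}\,x^iy^j$.
\end{itemize}
These descriptions also show that, on the smooth locus of $Y_1$, $\omega$ is a nowhere vanishing section of $\Omega^1(\log\Delta_1)$ with nonzero residue along $\Delta_1$. So the vector fields killed by $\omega$ form the sheaf $\mathcal{G}=\OO_{Y_1}(-K_{Y_1}-\Delta_1)$, and the solutions of $\omega(\partial)=1$ form a $\mathcal{G}$-torsor.

By (\ref{RS}), $\mathcal{G}$ is a direct summand of $\pi_{1*}\OO_X(-K-\Delta)$. Since $\Delta$ is reduced and $K$ is ample, $H^0(\OO_\Delta(-K))=0$. Together with Theorem~\ref{ekedahl} this gives $H^1(X,-K-\Delta)=0$. Thus $H^0(\mathcal{G})=H^1(\mathcal{G})=0$, and there is a unique global vector field $\partial$ on $Y_1$ with $\partial(f^p)=f^p$. As $\partial^p$ has the same property, $\partial^p=\partial$.

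Let $Y$ be the quotient of $Y_1$ by $\partial$. The equation $\omega(\partial)=1$ shows that $\partial$ is tangent to $\Delta_1$ and that $\dv\partial\le\Delta_1$. Let $\Theta_i$ be the images in $Y$ of the components of $\Delta_1$. They are disjoint because $\Delta$ is smooth. If $\partial$ vanishes along a component, the component is not integral for $\partial$, and we put $q_i=p^2$. Otherwise it is integral, and we put $q_i=p$. Then $\Theta$ pulls back to $(1-1/p)\Delta_1+(p-1)\dv\partial$. The lemma follows from (\ref{RS}) and the remark. \qed

\section{Proof of Proposition~\ref{klt}}\label{sec-klt}

Put $L=K_Y+\Theta$ and $v=L^2$. The divisor $L$ is ample. Moreover $qL=\pi_*\pi^*L$ is Cartier, being the norm of a Cartier divisor. In particular $L\cdot C\ge1/q$ for every curve $C$.

\subsection{Reduction to counting curves.}

Let $m$ be as in Theorem~\ref{das}. Take a resolution $Y'\to Y$ on which the moving part $H$ of $|\lfloor mL\rfloor|$ is free. Then $1\le H^2\le m^2v$, so $1\ll v$. Contract $(-1)$-curves of $H$-degree $0$ until none is left, and call the resulting surface $S$. By the cone theorem $N=K_S+3H$ is nef, and so
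\[
2N\cdot H\le(N+H)^2=\vol(K_{Y'}+4H)\le(4m+1)^2v.
\]
Now $K_S^2\ge-6N\cdot H$ and $p_g(S)\le h^0(\lfloor mL\rfloor)\le H^2+2$. Noether's formula gives $e(S)\ll v$.

Since the map is birational, some three sections of $\lfloor mL\rfloor$ have nonzero Jacobian. Its divisor $G\in|K_Y+3\lfloor mL\rfloor|$ contains every curve of $Y$ of $H$-degree $0$. Put
\[
n=3m+1,\qquad \Gamma=G+\Theta+3\{m\Theta\}.
\]
Then $\Gamma=\dv s+n\Theta$ for a rational $n$-canonical form $s$, and $\Gamma_{\red}\le\Gamma+\Theta$. A curve contracted by $Y'\to S$ is exceptional over $Y$ or is a component of $\Gamma$. As $Y$ has rational singularities, $e(Y)$ is at most $e(S)$ plus the number of components of $\Gamma$. It remains to show that this number is $\ll v\log q$.

\subsection{The log canonical model.}

Let $f\colon W\to Y$ be an isomorphism outside $\Gamma$ and a log resolution along $\Gamma$, and let $B=f^{-1}(\Gamma)_{\red}$. Write $a(E)>0$ for the log discrepancies of $(Y,\Theta)$. Then
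\[
n(K_W+B)\sim\dv_Ws+nB=f^*\Gamma+n\sum_{E\subset B}a(E)E=:\sum_{E\subset B}\beta_EE,
\]
where the $\beta_E$ are positive integers.

By the minimal model program and abundance for surfaces~\cite{Tan14}, $(W,B)$ has a log canonical model $h\colon W\to T$, with boundary $B_T=h_*B$. The divisor $P=h^*(K_T+B_T)$ is the positive part of $K_W+B$. Hence
\begin{equation}\label{degree}
(K_T+B_T)\cdot B_T=P\cdot B\le nP^2\le n\vol(K_Y+\Gamma_{\red})\le n(n+1)^2v.
\end{equation}

Call a point of $B_T$ \emph{special} if $T$ or $B_T$ is singular there. By adjunction~\cite[Section 3.3]{Ko13}, the degree of $K_T+B_T$ on a component of $B_T$ of geometric genus $g$ is $2g-2+\sum(1-1/j_x)$. The sum is over the points $x$ of the normalization which lie over special points, and $j_x\in\{2,3,\dots,\infty\}$. A positive number of this form is at least $1/42$. So (\ref{degree}) shows that $B_T$ has $\ll v$ components and $\ll v$ special points.

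Write $a_T(E)$ for the log discrepancies of $(T,B_T)$. Since $f^*L$ is nef and $f^*L\le K_W+B$, we have $f^*L\le P\le K_W+B$. Thus
\[
P-f^*L=\sum_{E\subset B}\bigl(a(E)-a_T(E)\bigr)E\ge0.
\]
It follows that $P$ is positive on every curve outside $B$, so $h$ contracts only components of $B$. As $B$ is connected and supports a nef and big divisor, $h(B)=B_T$. If $h$ contracts a component $C$ of $\Gamma$, then $(P-f^*L)\cdot C<0$, and so $a_T(C)<a(C)\le1$.

A divisor centered at a smooth point of a surface with smooth reduced boundary has log discrepancy at least $1$. So $h(C)$ is special. On the minimal resolution of the special points, the total transform of $B_T$ has normal crossings. For the same reason, $C$ appears on this resolution or is obtained from it by repeatedly blowing up nodes of the total transform.

Let $V\to T$ be obtained in this way, with all such $C$ extracted, and let $\Sigma$ be the reduced total transform of $B_T$. The map $Y\dashrightarrow V$ contracts no curve, so its inverse $V\to Y$ is a morphism. Its exceptional curves lie in $\Sigma$, and it maps $\Sigma$ onto $\Gamma_{\red}$.

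We use the classification of log canonical surface germs with nonempty reduced boundary~\cite[Section 3.3]{Ko13}. The dual graph of the minimal resolution, with the boundary branches included, is a chain, or a chain with two further leaves at one end. So, apart from at most three curves, the curves of $V$ over a special point form at most three chains of smooth rational curves, each of which meets the rest of $\Sigma$ in exactly two points. Altogether there are $\ll v$ such chains, and all but $\ll v$ components of $\Gamma$ belong to them.

\subsection{The length of a chain.}

Let $C_0,\dots,C_{\ell+1}$ be the components of $\Gamma$ in one chain, in order. We may assume that $\ell\ge1$. Put
\[
a_i=a(C_i),\qquad\beta_i=\beta_{C_i},\qquad M=\sum_{i=0}^{\ell+1}\beta_i\,L\cdot C_i.
\]
The sum of the numbers $M$ over all chains is at most $nL\cdot(K_Y+\Gamma_{\red})\ll v$. So it suffices to prove that $\ell\ll\log q+M$.

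On $Y$, the curves $C_i$ and $C_{i+1}$ meet at a point $y_i$, the image of the part of the chain between them. Let $d_i$ be the determinant of this part, with $d_i=1$ if it is empty. Then $C_i\cdot C_{i+1}=1/d_i$, and the divisors $d_iC_i$, $d_iC_{i+1}$ and $K_Y+C_i+C_{i+1}$ are Cartier at $y_i$.

Let $1\le i\le\ell$. Away from $y_{i-1}$ and $y_i$, the curve $C_i$ lies in the smooth locus and meets no other component of $\Gamma$. Moreover $(K_Y+\Gamma_{\red})\cdot C_i=0$, because $K_V+\Sigma$ has degree $0$ on every curve of the chain. Therefore
\[
\sum_j\beta_j\,C_j\cdot C_i=0,\qquad \sum_ja_j\,C_j\cdot C_i=-L\cdot C_i .
\]
Define
\[
u_i=\beta_i/a_i,\qquad c_i=a_ia_{i+1}/d_i,\qquad \lambda_i=a_i\,L\cdot C_i,\qquad \varphi_i=c_i(u_{i+1}-u_i).
\]
Then $1\le u_i\le q^2M$, $c_i\le1$ and $\lambda_i\ge q^{-2}$. Eliminating $C_i^2$ from the two equations gives
\begin{equation}\label{flux}
\varphi_i-\varphi_{i-1}=\lambda_iu_i\qquad(1\le i\le\ell).
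\end{equation}

Call $i$ \emph{good} if $\lambda_i\ge\min(c_{i-1},c_i)$. We claim that at least one of any two consecutive indices in $\{1,\dots,\ell\}$ is good. The Cartier index $r_i$ of $L$ at $y_i$ divides both $q$ and $1/c_i$. If $a_i=1$, then $\max(r_{i-1},r_i)L$ is Cartier along $C_i$, because $q$ is a prime power. So $i$ is good. This proves the claim for $q=p^2$, since the components of $\Theta$ are then disjoint. If $q=p$ and $a_i=1/p$, then $L\cdot C_i\ge1$ by Lemma~\ref{quot}(1),(2). So $\lambda_i\ge1/p\ge c_i$, and $i$ is again good.

By (\ref{flux}) the sequence $\varphi_i$ increases. Consider the indices $i$ with $\varphi_{i-1}\ge0$. On this range the product $\psi_i=\varphi_iu_{i+1}$ increases, and $q^{-2}\le\psi_i\le q^4M^2$. Let $i$ be a good index in the range. If $\lambda_i\ge c_i$, then $\varphi_i\ge c_iu_i$, so $u_{i+1}\ge2u_i$. If $\lambda_i\ge c_{i-1}$, then $\lambda_iu_i\ge\varphi_{i-1}$, so $\varphi_i\ge2\varphi_{i-1}$. In both cases $\psi_i\ge2\psi_{i-1}$. Hence the range contains at most $1+\log_2(q^6M^2)$ good indices.

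Reversing the chain gives the same bound for the indices with $\varphi_i\le0$, and at most one index lies in neither range. Thus $\ell\ll\log q+M$. \qed

\section{Examples.}\label{sec-ex}

We prove the last two assertions of Theorem~\ref{thmB}.

\subsection{Sharpness of (1).}

We use the Frobenius base change of a Lefschetz pencil, as in~\cite{ST26}. Let $S\to\mathbb{P}^1$ be the fibration given by a general pencil of plane quartics. Let $F$ be a fiber and $H$ the pullback of a line. Let $X$ be the base change by the Frobenius of $\mathbb{P}^1$. It has $A_{p-1}$ points over the nodes of the fibers, and $\alpha_p$ acts on it through the base. Its canonical class is the pullback of the ample class $H+(1-2/p)F$. So $K_X^2=9p-16$, while $e(X)=e(S)=19$.

\subsection{Sharpness of (2).}

Let $E$ be an ordinary elliptic curve, and let $\alpha\ne0$ be a regular form on $E$ which is a logarithmic differential. Choose points $P\neq Q$ and a function $\phi$ with $\dv\phi\equiv P-Q \bmod p$. The function $\dlog\phi/\alpha$ has degree $2$, so it has four branch values. We can change $\dlog\phi$ by any element of $\mathbb{F}_p\alpha$, so we may assume that its zeros are simple.

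For $0<a<p$, let $X_0$ be the normalization of the cover $w^p=\phi(s)\phi(t)^a$ of $E\times E$. It carries the vector field $w\partial_w$. Let $B$ be the union of the four fibers over $P$ and $Q$. Over the zeros of $\dlog\phi(s)+a\dlog\phi(t)$, the surface $X_0$ has $A_{p-1}$ points. Over the four nodes of $B$ it has toric points of types $\frac1p(1,a)$ and $\frac1p(1,-a)$. It is smooth elsewhere, and $K_{X_0}$ is the pullback of $(1-1/p)B$. So $K_{X_0}^2=8(p-1)^2/p$.

Resolving a toric point by a chain with self-intersections $-b_j$ lowers $K^2$ by at most $\sum(b_j-2)\le p-2$. Hence the minimal resolution $\tilde X$ has $0<K_{\tilde X}^2<8p$. Its only rational curves are the exceptional ones, so it is minimal of general type. Let $X$ be its canonical model. The action lifts to the resolution of the four toric points, where it is toric, and so $\mu_p$ acts on $X$.

As $e(X_0)=0$, the number $e(X)$ is the total number of the $b_j$ with $b_j\ge3$. If the ordinary continued fraction of $p/a$ has length $\ell$, then its Hirzebruch--Jung expansion has at least $\lfloor\ell/2\rfloor-1$ such entries. By Heilbronn's theorem~\cite{He69}, the average of $\ell$ over $a$ is asymptotic to $12\pi^{-2}\log2\,\log p$. So for large $p$ and a suitable $a$ we have $\log p\ll e(X)$ and $K_X^2<8p$.

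\subsection{Sharpness of the exponent in (3).}

Let $p\equiv1\bmod4$, and let $C_0$ be the curve $x^4+y^4+z^4=0$. Its Jacobian $J$ is isogenous to the cube of the elliptic curve with $j=1728$, so it is ordinary. The quaternion group $G$ acts on $C_0$ by $(x,y)\mapsto(ix,-iy)$ and $(x,y)\mapsto(y,-x)$. The only points with nontrivial stabilizer are the four points with $z=0$. They form one orbit, with stabilizer $\{\pm1\}$. So the quotient $\kappa\colon C_0\to E$ is an ordinary elliptic curve.

The map $(s,t)\mapsto\kappa(s)-\kappa(t)$ is smooth except at the nodes of its fiber over $0$. This fiber is the union of the graphs of the elements $\gamma\in G$, and its nodes are the points where the graphs of $\gamma$ and $-\gamma$ meet. Let $N_0$ be the sum of four graphs, one from each pair $\pm\gamma$. It is smooth and contains exactly one branch at each node.

Let $\psi\colon C\to C_0$ be the \'etale cover of degree $p^3$ induced by the Verschiebung $\mathsf{V}\colon J^{(p)}\to J$. Put $Y=C\times C$. Let $\delta\colon Y\to E$ be the induced difference map, and let $N$ be the preimage of $N_0$.

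The class of $N$ is divisible by $p$ in
\[
\mathrm{Pic}(Y)=\mathrm{Pic}(C)^{\oplus2}\oplus\mathrm{End}(\mathrm{Jac}\,C).
\]
Indeed, its degrees on the two factors are divisible by $p$. Its last component is $\psi^*\epsilon\,\psi_*$ for some $\epsilon\in\mathrm{End}(J)$. Here $\psi_*$ factors through $\mathsf V$, and $\psi^*$ factors through its dual, the Frobenius $\mathsf F$. Finally $\mathsf{F}\epsilon\mathsf{V}=p\,\epsilon^{(p)}$.

Choose $\phi\in k(E)$ such that $\dlog\phi$ is regular and nonzero. Then $\dv\phi$ is $p$ times a divisor of degree $0$, whose class is again divisible by $p$. So there is a function $g=g_1^p\,\delta^*\phi$ on $Y$ with $\dv g\equiv pN\bmod p^2$. Let $w^{p^2}=g$. Let $X\to Y_1\to Y$ be the normalizations of $Y$ in $k(Y)(w)$ and $k(Y)(w^p)$.

We check that $X$ is smooth. In a complete local ring of $Y$ we have $g=(1+t)(u\nu)^p$ up to a $p^2$-th power. Here $t$ is the pullback of a local parameter on $E$, $u$ is a unit, and $\nu$ is an equation of $N$. So $Y_1$ is given by $\zeta^p=t$, and $X$ is obtained from it by extracting a $p$-th root of $(1+\zeta)u\nu$.
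\begin{itemize}
\item Where $\delta$ is smooth, $Y_1$ is smooth with $\zeta$ as a coordinate. We can take $\nu=1$ or $\nu=\zeta^p$. The unit $(1+\zeta)u$ has $\zeta$-derivative $u$, so $X$ is smooth.
\item At a node, $t=xy$ and $\nu=x$. After multiplying $x$ and $y$ by mutually inverse units of $Y_1$, we have $\zeta^p=xy$ and $w^p=x$. The normalization is $k[[w,\zeta/w]]$.
\end{itemize}
Both $X\to Y_1$ and $Y_1\to Y$ are $\mu_p$-torsors outside a finite set. Hence $\mu_p$ acts nontrivially on $X$, and $K_X$ is the pullback of $K_Y$. In particular $K_X$ is ample, and
\[
K_X^2=p^2K_Y^2=2p^2e(Y)=2p^2c_2(X).
\]
This completes the proof of Theorem~\ref{thmB}.

\end{document}
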